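\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\F}{{\mathbb F}} \newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}} \newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}} \newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cA}{{\mathcal A}} \newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}} \newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}} \newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}} \newcommand{\cM}{{\mathcal M}}
\newcommand{\sm}{\setminus} \newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}} \newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\operatorname{Fr}} \newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\pD}{{}^pD}

\title{Topology of triple roots and Kloosterman sums of prime moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Kloosterman sums $S(a;P)$ of the ring $\F_q[t]$, where $a$ is
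fixed and $P$ runs over the primes. For every sufficiently large odd $q$ we
prove that these sums cancel with a power saving and take each sign for a
positive proportion of primes. More generally, their moments of all orders up
to a small power of $q$ are those predicted by the horizontal Sato--Tate
conjecture, and the Sato--Tate law holds up to a negative power of $q$,
uniformly in $\deg P$. The proof uses inclusion--exclusion and a vanishing
theorem for twisted cohomology of configuration spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be an odd prime power and $\psi$ a non-trivial additive character of
$\F_q$. For a rational function $g(t)$ set $e(g)=\psi(g_{-1})$, where $g_{-1}$
is the coefficient of $t^{-1}$ in the expansion of $g$ at infinity. The
{\it Kloosterman sum} of $a\in\F_q[t]$ and a monic modulus $c\in\F_q[t]$ is
$$S(a;c)=\sum_{x\bar x\equiv 1 \bmod c}e\Big(\frac{x+a\bar x}{c}\Big).$$
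These are the sums which occur in the circle method over $\F_q[t]$, see e.g.
\cite{SZ}. If $P$ is a {\it prime}, i.e. a monic irreducible polynomial, not
dividing $a$, then by Weil's bound
$$S(a;P)=2q^{\deg P/2}\cos\theta_P,\qquad \theta_P\in[0,\pi].$$

Fix $a\ne0$ and let $\deg P$ grow. The {\it horizontal Sato--Tate conjecture},
stated by N.~Katz \cite{K1} for the ring $\Z$, predicts that the angles
$\theta_P$ are equidistributed for the measure
$\frac2\pi\sin^2\theta\,d\theta$. Two of its consequences are well-known
problems in their own right. The {\it cancellation problem} is to prove that
the mean value of $\cos\theta_P$ tends to $0$. The {\it sign change problem} is
to prove that $S(a;P)$ takes both signs infinitely often.

Over $\Z$ both problems are open. \'E.~Fouvry and Ph.~Michel \cite{FM} found
sign changes for moduli with at most 23 prime factors. After a series of
improvements, a recent preprint of Y.~Xiao and H.~Li \cite{XL} reduces this
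number to 4.

Katz \cite{K2} proved the {\it vertical} law, in which $a$ runs over all
residues of one large prime.

C.-L.~Chai and W.-C.~W.~Li \cite{CL} proved a horizontal law over function
fields for a different family of sums; see also \cite{FLLX}. They take the
character $\psi\circ\Tr$ of each residue field, so that in our notation their
sums are $S(aP'^2;P)$, where $P'=dP/dt$. Those are the Frobenius traces of one
sheaf on the $t$-line, and Deligne's equidistribution theorem applies to them.
This argument does not apply to $S(a;P)$.

W.~Sawin and M.~Shusterman \cite{SS1}, \cite{SS2} estimated short sums of trace
functions over $\F_q[t]$, and their sums over primes. There the argument varies
and the modulus is fixed. For the sums $S(a;P)$ with varying $P$, as far as I
know, both problems were open for every $q$.

In this paper both problems are solved for all sufficiently large odd $q$,
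including prime $q$. Set $X_k(\theta)=\sin(k+1)\theta/\sin\theta$. The main
result (Theorem 4) is the estimate
\begin{equation}\label{main}
\Big|\sum_{\deg P=n}X_k(\theta_P)\Big|\le(2k)^{53n}\,q^{\,n-\frac12[n/10]}
\end{equation}
for all odd $q$, all $k\ge1$ and all $n\ge10$ greater than $\deg a$. It gives
the conjectured $k$-th moment, with a power saving, as soon as
$q>(2k)^{1060}$. It also gives the Sato--Tate law with an error
$O(q^{-1/2500})$, uniformly in $n$. I do {\it not} prove the exact law for a
fixed $q$, which would require all $k$ at once. The constants are not
optimized.

The method has a parallel in V.~A.~Vassiliev's study of spaces of knots \cite{V}.
There the inclusion--exclusion formula is turned into a filtered space of
simplices, whose terms are configuration spaces with sign-twisted coefficients.
The local homology at a degenerate configuration is a tensor product over its
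groups of points. Groups of a special kind then kill the homology of highest
dimensions: by Proposition 7 of \cite{V}, one group of two points kills the top
dimension, and two such groups kill the next one as well.

We apply inclusion--exclusion to the roots of the modulus. This expresses the
sum over primes through the cohomology of a configuration space with
coefficients in a product of Kloosterman sheaves. For us the special groups are
those of at least {\it three} roots, colliding while another root goes to
infinity. Each of them kills one more dimension of the local cohomology, and
the Lefschetz theorem allows us to prescribe $[n/10]$ such groups at once.

Some ideas are borrowed. Perverse sheaves and vanishing cycles were
used to kill high-dimensional cohomology by Katz in the appendix to \cite{H},
and by Sawin and Shusterman. The passage to arithmetic for a fixed large $q$,
through an exponential bound on Betti numbers, follows J.~Ellenberg,
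A.~Venkatesh and C.~Westerland \cite{EVW}. We obtain this bound by the method
of \cite{K4}; a reduction modulo 2 makes its base polynomial in $k$.
\medskip

{\sc Notation.} We fix $q$, $a\ne0$, $k\ge1$ and $n\ge10$ with $n>\deg a$, and
set $r=[n/10]$, $\kappa=\bar\F_q$. Sheaves have coefficients in $\bar\Q_2$,
which we identify with $\C$. Cohomology is always taken over $\kappa$. The sum
and the alternating sum of the dimensions of the groups $H^j_c$ are denoted by
$h_c$ and $\chi_c$. The Artin--Schreier sheaf with trace function $\psi(f)$ is
denoted by $\cA(f)$.

\section{The Kloosterman sheaf}

Let $\pi:\Gm^2\to\Gm$ be the map $(\xi,\xi')\mapsto\xi\xi'$.
\medskip

{\sc Theorem 1} (P.~Deligne, N.~Katz; see \cite{K2}, 4.1.1, 7.4.3 and 11.1).
{\it The sheaves $R^j\pi_!\cA(\xi+\xi')$ vanish for $j\ne1$. For $j=1$ we get a
lisse sheaf $\cK$ of rank $2$ with the following properties.

a) Let $E$ be a finite extension of $\F_q$ and $y\in E^*$. The Frobenius of $E$
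acts on $\cK_y$ with trace $-\sum_{\xi\in E^*}\psi(\Tr(\xi+y/\xi))$ and
determinant $|E|$. Both eigenvalues have absolute value $|E|^{1/2}$.

b) The inertia group at $0$ acts on $\cK$ tamely, unipotently and
non-trivially.

c) The geometric monodromy group of $\cK$ is Zariski dense in $SL_2$.}
\medskip

Set $\cF=\operatorname{Sym}^k\cK$. This sheaf is pure of weight $k$ and
geometrically self-dual.
\medskip

{\sc Lemma 1.} {\it Let $P$ be a prime of degree $n$ and $z\in\F_{q^n}$ a root
of $P$. The Frobenius of $\F_{q^n}$ acts on the stalk of $\cF$ at
$a(z)/P'(z)^2$ with trace $(-1)^kq^{kn/2}X_k(\theta_P)$.}
\medskip

{\it Proof.} By the residue theorem, $e(g/P)=\psi(\Tr(g(z)/P'(z)))$ for any
polynomial $g$. The substitution $x(z)=P'(z)\xi$ turns $S(a;P)$ into the sum of
Theorem 1a) with $y=a(z)/P'(z)^2$. Thus the eigenvalues on $\cK_y$ are
$-q^{n/2}\exp(\pm\sqrt{-1}\,\theta_P)$. \quad $\Box$

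\section{Simplest examples: one group of points}

For distinct points $\xi_1,\dots,\xi_m$ of the line set
$D_i=\prod_{j\ne i}(\xi_i-\xi_j)$. Fix $\beta\in\kappa^*$ and consider the local
system with fibers
\begin{equation}\label{model}
\cF_{\beta/D_1^2}\otimes\dots\otimes\cF_{\beta/D_m^2}.
\end{equation}

{\sc Example 1.} If $m=2$, then $D_1^2=D_2^2$. Since $\cF$ is self-dual,
(\ref{model}) has a non-zero invariant vector.
\medskip

{\sc Example 2.} Let $m=3$ and $(\xi_1,\xi_2,\xi_3)=(1/w,0,w)$. Then
$D_1=w^{-2}-1$, $D_2=1$, $D_3=w^2-1$. A small loop around $w=0$ acts only on
the first factor of (\ref{model}).
\medskip

More generally, for any $m\ge3$ choose distinct
$\gamma_2,\dots,\gamma_m\in\kappa$ and consider the following elements of the
field $F=\kappa(w)$:
\begin{equation}\label{curve}
\xi_1=w^{2-m},\qquad \xi_j=\gamma_jw\quad(j=2,\dots,m).
\end{equation}

{\sc Lemma 2.} {\it For the configuration (\ref{curve}), the representation
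(\ref{model}) of the absolute Galois group $\Gal(F)$ has no non-zero
invariants.}
\medskip

{\it Proof.} Let $G\subset SL_2^m$ be the Zariski closure of the image of
$\Gal(F)$, acting on the $m$ stalks $\cK_{\beta/D_i^2}$. At $w=0$ the function
$D_1$ has a pole of order $(m-1)(m-2)>0$, while $D_2,\dots,D_m$ are regular and
non-zero.

Since $D_1$ is not constant, the function $\beta/D_1^2$ maps $\Gal(F)$ onto an
open subgroup of the geometric fundamental group of $\Gm$. By Theorem 1c) and
the connectedness of $SL_2$, the group $G$ projects onto the first factor. By
Theorem 1b), the inertia group at $w=0$ provides an element
$(u,1,\dots,1)\in G$ with $u\ne1$ unipotent. Therefore
$G\cap(SL_2\times1\times\dots\times1)$ is a non-central normal subgroup of
$SL_2$, hence all of $SL_2$. This group has no invariants in
$\operatorname{Sym}^k$ for $k\ge1$. \quad $\Box$

\section{The space of moduli and its resolution}

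Let $Y$ be the space of monic polynomials $c$ of degree $n$ which are prime to
$ac'$. It is the complement in $\A^n$ of a discriminant hypersurface, in
particular it is smooth and affine. Let $\tilde Y\to Y$ be the covering whose
points are the ordered collections $(x_1,\dots,x_n)$ of roots of $c$. For any
root $z$ of $c$ set
$$y(z)=a(z)/c'(z)^2.$$

Given a lisse sheaf $\cG$ on $\Gm$, denote by $N(\cG)$ the lisse sheaf on $Y$
with fibers
$$N(\cG)_c=\bigotimes_{c(z)=0}\cG_{y(z)}.$$
It is obtained by descent from $\tilde Y$, where the symmetric group permutes
the factors without signs. Set $\cL=N(\cF)$.

To any $c\in Y$ we attach the simplex spanned by its $n$ roots. In the
topological setting of \cite{V}, the union of such simplices is filtered by
skeleta. Its $i$-th stratum is a bundle of open simplices over the space of
pairs ($c$, a set of $i$ roots of $c$), and contributes the homology of this
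space with coefficients in the sign local system. We need only the algebraic
form of these terms. Let $\cE$ be the rank $n$ sheaf on $Y$ whose fiber is
freely generated by the roots of $c$. Then $\wedge^i\cE$ is generated by the
oriented faces with $i$ vertices. Set
$$\cL_i=\cL\otimes\wedge^i\cE,\qquad i=0,\dots,n.$$
These sheaves are pure of weight $kn$ and geometrically self-dual.
\medskip

{\sc Proposition 1.}
$$\sum_{\deg P=n}X_k(\theta_P)=\frac{(-1)^k}{q^{kn/2}}
\sum_{i=1}^n(-1)^{i-1}\frac in\sum_j(-1)^j\tr\big(\Fr\,|\,H^j_c(Y,\cL_i)\big).$$

{\it Proof.} For $c\in Y(\F_q)$ we have
$$\sum_i(-u)^i\tr(\Fr\,|\wedge^i\cE_c)=\prod_{P|c}(1-u^{\deg P}).$$
Differentiating at $u=1$, we see that
$\sum_i(-1)^{i-1}\frac in\tr(\Fr\,|\wedge^i\cE_c)$ equals $1$ if $c$ is prime
and $0$ otherwise. All primes of degree $n$ belong to $Y(\F_q)$, because
$n>\deg a$. For a prime $c$, Frobenius permutes the $n$ factors of $\cL_c$
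cyclically. Its trace is therefore the trace of $\Fr^n$ on one factor, which is
given by Lemma 1. It remains to apply the Grothendieck trace formula.
\quad $\Box$

\section{Triple roots and vanishing of cohomology}

In this section all varieties are over $\kappa$.
\medskip

{\sc Theorem 2.} {\it $H^j(\tilde Y,\cL)=0$ for all $j<r$.}
\medskip

{\sc Corollary 1.} {\it $H^j_c(Y,\cL_i)=0$ for all $i$ and all $j>2n-r$.}
\medskip

Indeed, on $\tilde Y$ the sheaf $\cL_i$ becomes a sum of copies of $\cL$, so
$H^*(Y,\cL_i)$ embeds in a sum of copies of $H^*(\tilde Y,\cL)$. Now apply
Poincar\'e duality. \quad $\Box$

\subsection{Prescribing degenerate groups}

We use the perverse t-structure and the following facts from \cite{BBD}, \S\S\
2.2, 4.0 and 4.1. A lisse sheaf on a smooth variety of pure dimension $d$
belongs to $\pD^{\ge d}$. The category $\pD^{\ge d}$ is preserved by $Ru_*$ for
an open embedding $u$, by $u^!$ for a closed embedding, and (Artin's theorem)
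by $Ru_!$ for an affine morphism. On a variety of dimension $\le b$, its objects
have no cohomology sheaves in degrees $<d-b$.
\medskip

{\sc Lemma 3.} {\it Let $W$ be projective, $K\in\pD^{\ge n}(W)$, and let
$\Lambda\subset W$ be the common zero set of $s$ sections of an ample line
bundle. Let $B\subset\Lambda$ be closed, of dimension $\le b$, where $b\ge0$.
Then the restriction $H^j(W,K)\to H^j(\Lambda\sm B,K)$ is injective for
$j<n-s-b$.}
\medskip

{\it Proof.} Let $W_1$ be the zero set of the first section and $u$ the
embedding of its affine complement. Then $H^j_c(W\sm W_1,K)=0$ for $j<n$, so
the restriction to $W_1$ is injective in these degrees. The triangle
$u_!u^*K\to K\to K|_{W_1}$ shows that $K|_{W_1}\in\pD^{\ge n-1}$. After $s$
steps we find that $K|_\Lambda\in\pD^{\ge n-s}$, and that the restriction to
$\Lambda$ is injective for $j<n-s$. Finally, the cohomology of $K|_\Lambda$
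with supports in $B$ vanishes in degrees $<n-s-b$. \quad $\Box$
\medskip

We take $W=(\PP^1)^n$, and let $K$ be the derived direct image of $\cL$ under
the open embedding $\tilde Y\to W$. Then $K\in\pD^{\ge n}$ and
$H^*(W,K)=H^*(\tilde Y,\cL)$.

Let $\Theta\subset\PP^1$ consist of $\infty$ and the roots of $a$. Choose
distinct points $z_1,\dots,z_r\notin\Theta$. Define $\Lambda$ as the set of all
$x=(x_1,\dots,x_n)\in W$ satisfying the inequality of divisors
$$[x_1]+\dots+[x_n]\ \ge\ [\infty]+3[z_1]+\dots+3[z_r].$$
This inequality amounts to $3r+1$ linear conditions on the binary form with
roots $x_i$. Hence $\Lambda$ is the common zero set of $3r+1$ sections of the
ample bundle ${\mathcal O}(1,\dots,1)$.
\medskip

{\sc Definition.} Let $x\in W$. An index $i$ is {\it free} if
$x_i\notin\Theta$ and $x_i\ne x_j$ for all $j\ne i$. The other indices are
divided into {\it groups} according to the value of $x_i$. The number of
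non-free indices is denoted by $M(x)$. The point $x$ is {\it moderate} if
$2M(x)<n$.
\medskip

{\sc Lemma 4.} {\it The non-moderate points of $\Lambda$ lie in a closed subset
$B\subset\Lambda$ of dimension $\le n-4r-1$.}
\medskip

{\it Proof.} Fix the partition into free indices and groups, and fix which
groups lie at which points of $\Theta\cup\{z_1,\dots,z_r\}$. This divides
$\Lambda$ into finitely many strata. The groups lying at these fixed points
contain at least $3r+1$ indices, and any other group contains at least two.
Hence a stratum with $M$ non-free indices has dimension at most
$$(n-M)+\frac{M-3r-1}2=n-\frac{M+3r+1}2.$$
If $M\ge n/2\ge5r$, this number is less than $n-4r$. \quad $\Box$
\medskip

{\sc Proposition 2.} {\it If $x\in\Lambda$ is moderate, then the stalk $K_x$
has no cohomology in degrees $<r$.}
\medskip

Theorem 2 follows from this proposition. Indeed, by Lemmas 3 and 4 the group
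$H^j(W,K)$ with $j<r$ embeds in $H^j(\Lambda\sm B,K)$, which vanishes by
Proposition 2. The proposition is proved in the next two subsections.

\subsection{The local complex is a tensor product}

Fix a moderate point $x\in\Lambda$. Choose $z_0\notin\Theta$ different from all
$x_i$, and use the coordinate $\tau=1/(t-z_0)$ on $\PP^1$. We get coordinates
$\tau_1,\dots,\tau_n$ on $W$ near $x$. Set
$$\eps=\tau_1\cdots\tau_n,\qquad b(\tau)=\tau^{2n-4}a(z_0+1/\tau).$$
Then $\eps(x)=0$, because some $x_i$ equals $\infty$. On the affine
$\tau$-line, $b$ has zeros and poles only in $\Theta$. Since
$x_i-x_j=(\tau_j-\tau_i)/(\tau_i\tau_j)$, the function $y_i=y(x_i)$ is given by
\begin{equation}\label{yi}
y_i=\frac{\eps^2\,b(\tau_i)}{\prod_{j\ne i}(\tau_i-\tau_j)^2}.
\end{equation}

Let $I_0,\dots,I_g$ be the groups of $x$, where $I_0$ is the group at
$t=\infty$, i.e. at $\tau=0$. Set $Q_l(\tau)=\prod_{i\in I_l}(\tau-\tau_i)$.
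Let $u_l(\tau)$ be the remainder of $\prod_{j\notin I_l}(\tau-\tau_j)$ modulo
$Q_l$ if $l\ge1$, and modulo $\tau Q_0$ if $l=0$. Then
\begin{equation}\label{local}
\eps=(-1)^nQ_0(0)u_0(0),\qquad
y_i=\frac{\eps^2\,b(\tau_i)}{Q_l'(\tau_i)^2\,u_l(\tau_i)^2}\quad(i\in I_l).
\end{equation}
Let $A_l$ be the affine space whose coordinates are the $\tau_i$, $i\in I_l$,
and the coefficients of $u_l$. We have defined a map $\rho$ from a neighborhood
of $x$ to $A_0\times\dots\times A_g$.
\medskip

{\sc Lemma 5.} {\it The map $\rho$ is smooth at $x$.}
\medskip

{\it Proof.} The non-free coordinates $\tau_i$ are among the components of
$\rho$. So it suffices to fix them and to prove that the free coordinates map
submersively to $(u_0,\dots,u_g)$. The free $\tau_j$ are distinct, so we can
replace them by the coefficients of the monic polynomial $U$ having them as
roots. Its degree is $n-M(x)\ge M(x)+1$. The polynomials
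$\tau Q_0,Q_1,\dots,Q_g$ are pairwise coprime, of total degree $M(x)+1$.
Therefore the affine map sending $U$ to its residues modulo these polynomials
is surjective. Each $u_l$ is the corresponding residue multiplied by a fixed
invertible one. \quad $\Box$
\medskip

Set $Z_0=A_0$, with the function $\eps$ given by (\ref{local}). For $l\ge1$ set
$Z_l=\A^1\times A_l$, with $\eps$ the first coordinate. The fiber product of
all $Z_l$ over the $\eps$-line is $A_0\times\dots\times A_g$. Let
$x^{(l)}\in Z_l$ be the image of $x$. Let $Z_l^\circ\subset Z_l$ be the open
set on which $\eps\ne0$, the points $\tau_i$ ($i\in I_l$) are distinct and lie
outside $\Theta$, and all $u_l(\tau_i)$ are non-zero. The last condition holds
automatically near $x^{(l)}$. Formula (\ref{local}) defines a lisse sheaf
$$\cL^{(l)}=\bigotimes_{i\in I_l}y_i^*\cF$$
on $Z_l^\circ$. Let $K^{(l)}$ be its derived direct image on $Z_l$.

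We use nearby cycles with respect to $\eps$, see \cite{I}. Recall that their
stalk at a point is the cohomology of the {\it Milnor fiber}, i.e. of the
geometric generic fiber of the henselization at this point over the
henselization of the $\eps$-line at $0$. Denote by $\Psi$ the stalk at $x$ of
the nearby cycles of $K$, and by $\Psi_l$ the stalk at $x^{(l)}$ of those of
$K^{(l)}$. Thus $\Psi_l=R\Gamma(T_l,\cL^{(l)})$, where $T_l$ is the preimage of
$Z_l^\circ$ in the Milnor fiber. In particular, $\Psi_l$ has no cohomology in
negative degrees.
\medskip

{\sc Lemma 6.} {\it The complex $\Psi$ is a direct sum of copies of
$\Psi_0\otimes\dots\otimes\Psi_g$.}
\medskip

{\it Proof.} If $j$ is free, then by (\ref{yi}) $y_j$ is the product of
$\eps^2$ and a function invertible at $x$. Hence $y_j^*\cF$ is lisse near $x$
outside the divisor $\eps=0$. On the Milnor fiber, $y_j$ has a compatible system
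of roots of all orders prime to $q$. Since $\cF$ is tame at $0$, the sheaf
$y_j^*\cF$ is constant there. By the projection formula, the free indices
therefore only tensor $\Psi$ with a vector space.

Near $x$, the set $\tilde Y$ is the preimage under $\rho$ of the fiber product
of the sets $Z_l^\circ$. The product of the non-free factors of $\cL$ is the
pullback of the external product of the sheaves $\cL^{(l)}$. Direct images and
nearby cycles commute with this pullback, by Lemma 5 and smooth base change.
Over the generic point of the $\eps$-line, direct images commute with external
products (\cite{D1}, Th\'eor\`emes de finitude, 1.9 and the Appendix). Finally,
by O.~Gabber's K\"unneth theorem (\cite{I}, Th\'eor\`eme 4.7), the nearby
cycles of an external product on a fiber product over a henselian trait are the
external product of the nearby cycles of the factors. \quad $\Box$

\subsection{Groups of at least three points have no local cohomology in
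dimension zero} $\ $
\medskip

{\sc Lemma 7.} {\it If the group $I_l$ lies outside $\Theta$ and consists of
$m\ge3$ indices, then $H^0(\Psi_l)=0$.}
\medskip

{\it Proof.} Here $l\ge1$, so $Z_l$ is smooth over the $\eps$-line. Its Milnor
fiber is connected and normal, hence $T_l$ is connected. A section of a lisse
sheaf on $T_l$ is determined by its value at one point. So it suffices to find a
field $F'$ and an $F'$-point of $T_l$ at which $\cL^{(l)}$ has no
$\Gal(F')$-invariants.

Number the indices of $I_l$ by $1,\dots,m$. Let $\tau_*$ be the common value of
the $\tau_i$ at $x^{(l)}$, and $u_*$ the polynomial $u_l$ at this point. Take
$F=\kappa(w)$ and $\xi_i\in F$ as in (\ref{curve}). Define a point of $Z_l$
with values in the ring $F[[s]]$ by
$$\eps=s^{m-1},\qquad\tau_i=\tau_*+s\xi_i,\qquad u_l=u_*.$$
It sends the closed point to $x^{(l)}$, so it factors through the
henselization at $x^{(l)}$. It sends the generic point to $Z_l^\circ$. By
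(\ref{local}),
$$y_i=\frac{b(\tau_i)}{D_i^2\,u_*(\tau_i)^2}.$$
This is a unit of $F[[s]]$ with residue $\beta/D_i^2$, where
$\beta=b(\tau_*)/u_*(\tau_*)^2\in\kappa^*$. Thus $\Gal(F((s)))$ acts on the
stalk of $\cL^{(l)}$ through its quotient $\Gal(F)$, by the representation
(\ref{model}).

Let $F'$ be a compositum of $F((s))$ and an algebraic closure of
$\kappa((s))$. Our generic point lifts to an $F'$-point of $T_l$. Any finite
extension of $\kappa((s))$ is given by an Eisenstein polynomial, which remains
Eisenstein over $F((s))$. So $F'$ is a union of totally ramified extensions of
$F((s))$, and $\Gal(F')\to\Gal(F)$ is surjective. Lemma 2 completes the proof.
\quad $\Box$
\medskip

{\it Proof of Proposition 2.} Lemma 7 applies to the $r$ groups lying at
$z_1,\dots,z_r$. By Lemma 6, $\Psi$ has no cohomology in degrees $<r$. Near
$x$, the complex $K$ is the direct image of its restriction to the set
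$\eps\ne0$. Therefore $K_x$ is the cohomology of the inertia group of the
$\eps$-line at $0$ with coefficients in $\Psi$, and it also vanishes in degrees
$<r$. This proves Proposition 2 and Theorem 2. \quad $\Box$

\section{Betti numbers}

Set $\cM=\cL_0\oplus\dots\oplus\cL_n$.
\medskip

{\sc Theorem 3.} $h_c(Y,\cM)\le(2k)^{53n}$.
\medskip

We use two known results.
\smallskip

(A) (Deligne's weak Lefschetz theorem, see \cite{K3}, 3.4.1.) Let
$V\subset\A^N$ be closed and smooth of pure dimension $d\ge1$, and let $\cM$ be
lisse on $V$. For a general hyperplane section $V_1$, the restriction
$H^j(V,\cM)\to H^j(V_1,\cM)$ is injective for $j<d$.
\smallskip

(B) (\cite{K4}, Theorem 12; see also \cite{WZ}.) Let $V\subset\A^N$ be given by
$R$ equations of degrees $\le\delta$, and let $f$ be a polynomial of degree
$\le\delta$. Then $h_c(V,\cA(f))\le3(\delta+2)^{N+R}$.

\subsection{Reduction to Euler characteristics}

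We embed $Y$ in $\A^{4n}$ as the closed set of triples of polynomials
$(c,v_1,v_2)$ such that
\begin{equation}\label{bezout}
v_1ac'+v_2c=1,\qquad\deg v_1<n,\quad\deg v_2<2n.
\end{equation}
This is a system of $3n$ equations of degree $\le2$. By a {\it section} of $Y$
we mean its intersection with at most $n$ affine hyperplanes.
\medskip

{\sc Lemma 8} (cf. \cite{K4}). {\it
$h_c(Y,\cM)\le2^{n+1}\max|\chi_c(V,\cM)|$, where $V$ runs over the sections of
$Y$.}
\medskip

{\it Proof.} Let $V$ be a smooth section of pure dimension $d$. Since $\cM$ is
self-dual, $h_c$ and $\chi_c$ can be computed from the ordinary cohomology of
$V$, which vanishes in degrees $>d$. If $d=0$, then $h_c=\chi_c$. If $d\ge1$,
take a general hyperplane section $V_1$, which is smooth by Bertini's theorem.
By (A), the Betti numbers of $V$ in degrees $<d$ add up to at most
$h_c(V_1,\cM)$. The remaining one exceeds their sum by at most
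$|\chi_c(V,\cM)|$. Hence
$$h_c(V,\cM)\le|\chi_c(V,\cM)|+2h_c(V_1,\cM),$$
and the lemma follows by induction. \quad $\Box$

\subsection{Reduction modulo 2}

Call two lisse sheaves {\it congruent} if their reductions, which are
representations of the fundamental group over $\bar\F_2$, have the same
composition factors. The Euler characteristic is preserved by reduction and is
additive. Hence congruent sheaves have the same $\chi_c$ on any subvariety.

Congruence is compatible with tensor products. It is also preserved by the
operation $N$ of \S\ 4. Indeed, a filtration of a representation induces a
filtration of its $n$-th tensor power, stable under permutations, whose graded
object is the tensor power of the graded representation.

Let $m$ be the number of binary digits of $k$, so that $k<2^m\le2k$. Let
$\cK_\nu$ be the sheaf of Theorem 1 built from the character $\psi^{2^\nu}$,
which is non-trivial because $q$ is odd. The next lemma is a form of
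Steinberg's tensor product theorem for $SL_2$.
\medskip

{\sc Lemma 9.} {\it There is a set ${\mathcal J}$ of subsets of
$\{0,\dots,m-1\}$ such that $\cF$ is congruent to
$\cG=\bigoplus_{J\in{\mathcal J}}\bigotimes_{\nu\in J}\cK_\nu$.}
\medskip

{\it Proof.} Set $\phi_k(\lambda)=\lambda^k+\lambda^{k-2}+\dots+\lambda^{-k}$.
Then
$$\phi_{2j+1}(\lambda)=(\lambda+\lambda^{-1})\phi_j(\lambda^2),\qquad
\phi_{2j}(\lambda)=\phi_j(\lambda^2)+\phi_{j-1}(\lambda^2).$$
By induction we get an identity of Laurent polynomials over $\Z$,
\begin{equation}\label{digits}
\phi_k(\lambda)=\sum_{J\in{\mathcal J}}\prod_{\nu\in J}
(\lambda^{2^\nu}+\lambda^{-2^\nu}).
\end{equation}
The sets $J$ occurring for $\phi_k$ contain $0$ exactly when $k$ is odd. So no
set occurs for both $\phi_j$ and $\phi_{j-1}$, and by induction no set is
repeated in (\ref{digits}). Comparing degrees, we see that all $\nu$ are less
than $m$.

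Consider any Frobenius element. By Theorem 1a), its determinant on $\cK_\nu$ is
$1$ modulo 2, and its trace on $\cK_{\nu+1}$ is congruent to the square of its
trace on $\cK_\nu$. So if its reduced eigenvalues on $\cK$ are
$\lambda^{\pm1}$, then those on $\cK_\nu$ are $\lambda^{\pm2^\nu}$. By
(\ref{digits}), it has the same reduced eigenvalues on $\cF$ and on $\cG$,
counted with multiplicities. The lemma now follows from the theorems of
Chebotarev and Brauer--Nesbitt. \quad $\Box$

\subsection{Proof of Theorem 3}

Let $V$ be a section of $Y$. Let $V'\to V$ be the finite \'etale covering whose
points over $c$ are all collections $(d_*,d_0,\dots,d_{m-1})$ of monic divisors
of $c$. On $V'$ consider the lisse sheaf $\cH$ with fibers
$$\bigotimes_{\nu=0}^{m-1}\ \bigotimes_{d_\nu(z)=0}(\cK_\nu)_{y(z)}.$$
Let $V''\subset V'$ be the open and closed subset on which
$\{\nu:d_\nu(z)=0\}\in{\mathcal J}$ for every root $z$ of $c$.

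The direct image of $\cH|_{V''}$ on $V$ is the tensor product of $N(\cG)$ and
the permutation sheaf generated by the divisors $d_*$. Since signs disappear
modulo 2, this permutation sheaf is congruent to $\bigoplus_i\wedge^i\cE$.
Hence by Lemma 9
\begin{equation}\label{chi}
\chi_c(V,\cM)=\chi_c(V'',\cH).
\end{equation}

Now we realize $\cH$ by exponential sums. Let $\hat V\to V'$ parametrize, in
addition, polynomials $f_\nu,\tilde f_\nu$ of degrees $<\deg d_\nu$ and $g_\nu$
of degree $<2n$, for $\nu=0,\dots,m-1$, such that
\begin{equation}\label{hat}
f_\nu\tilde f_\nu\,(c/d_\nu)^2=a+g_\nu d_\nu.
\end{equation}
Let $\Phi$ be the sum over $\nu$ of the coefficients of $t^{\deg d_\nu-1}$ in
$2^\nu(f_\nu+\tilde f_\nu)$.

For any root $z$ of $d_\nu$ set $\xi=f_\nu(z)/d_\nu'(z)$ and
$\xi'=\tilde f_\nu(z)/d_\nu'(z)$. After ordering the roots, these coordinates
identify $\hat V$ with the family of products of the hyperbolas $\xi\xi'=y(z)$,
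one for each pair $(\nu,z)$. By Lagrange interpolation,
$\Phi=\sum2^\nu(\xi+\xi')$. By Theorem 1 and the K\"unneth formula, the direct
image with compact supports of $\cA(\Phi)$ on $V'$ is a single lisse sheaf
$\cH'$, placed in degree $\sum_\nu\deg d_\nu$. It differs from $\cH$ only by
the sign characters which come from permuting odd-dimensional factors. Thus
$\cH'$ is congruent to $\cH$, and (\ref{chi}) gives
$$|\chi_c(V,\cM)|=|\chi_c(V'',\cH')|\le h_c(V',\cH')=h_c(\hat V,\cA(\Phi)).$$

The degrees of $d_*,d_0,\dots,d_{m-1}$ divide $\hat V$ into $(n+1)^{m+1}$ open
and closed parts. We describe each part in an affine space, taking as variables
the coefficients of all our polynomials and of the cofactors $c/d_*$,
$c/d_\nu$. The numbers of variables and equations are at most as follows.
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
& Variables & Equations \\
\hline
The space $Y$, by (\ref{bezout}) & $4n$ & $3n$ \\
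The hyperplanes & $0$ & $n$ \\
The $m+1$ factorizations of $c$ & $(m+1)n$ & $(m+1)n$ \\
The relations (\ref{hat}) & $4mn$ & $3mn$ \\
\hline
\end{tabular}
\end{center}
\smallskip
The entries add up to $10n+9mn\le19mn$. All equations have degree $\le4$, and
$\Phi$ is linear. By (B) and Lemma 8,
$$h_c(Y,\cM)\le2^{n+1}\cdot3\,(n+1)^{m+1}\,6^{19mn}.$$
For $n\ge10$ we have $3\cdot2^{n+1}\le2^{2n}$ and $(n+1)^{m+1}\le2^{mn}$. Since
$6^{19}<2^{50}$, the right-hand side is at most $2^{53mn}\le(2k)^{53n}$.
\quad $\Box$

\section{Kloosterman sums of prime moduli}

{\sc Theorem 4.} {\it The estimate (\ref{main}) holds for any odd $q$, any
non-zero $a\in\F_q[t]$, any $k\ge1$ and any $n\ge10$ such that $n>\deg a$.}
\medskip

{\it Proof.} By Deligne's theorem (\cite{D2}, 3.3.1), the eigenvalues of
Frobenius on $H^j_c(Y,\cL_i)$ have absolute values $\le q^{(kn+j)/2}$. By
Corollary 1 only the degrees $j\le2n-r$ occur. So the right-hand side in
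Proposition 1 is at most $h_c(Y,\cM)\,q^{n-r/2}$ in absolute value. Apply
Theorem 3. \quad $\Box$
\medskip

There are at least $q^n/2n$ primes of degree $n$. Denoting the mean value over
them by $\langle\ \cdot\ \rangle_n$, we get
\begin{equation}\label{mean}
|\langle X_k(\theta_P)\rangle_n|\le2n\,(2k)^{53n}q^{-\frac12[n/10]}.
\end{equation}
The functions $X_0=1,X_1,X_2,\dots$ are orthonormal for the Sato--Tate measure,
and $X_k$ is a polynomial of degree $k$ in $\cos\theta$. This gives the
following statement.
\medskip

{\sc Corollary 2} (cancellation and moments). {\it Let $q$ be odd and $a\ne0$.

1. If $q>2^{1060}$, then $\delta=\frac1{20}-\frac{53}{\log_2q}$ is positive,
and as $n\to\infty$
$$\sum_{\deg P=n}S(a;P)=O\big(q^{(3/2-\delta)n}\big).$$

2. If $q>(2k)^{1060}$, then $\langle(q^{-n/2}S(a;P))^k\rangle_n$ converges
exponentially fast to
$\frac2\pi\int_0^\pi(2\cos\theta)^k\sin^2\theta\,d\theta$.} \quad $\Box$
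\medskip

{\sc Corollary 3} (sign changes). {\it Let $q>2^{2120}$ be odd and $a\ne0$.
Each of the inequalities $S(a;P)>0$ and $S(a;P)<0$ holds for a proportion at
least $\frac18-o(1)$ of the primes of degree $n$, as $n\to\infty$.}
\medskip

{\it Proof.} On the segment $[-2,2]$, the indicator function of the set
$\pm s>0$ is at least $(s^2\pm2s)/8$. For $s=2\cos\theta_P$, the mean values of
$s$ and $s^2$ tend to $0$ and $1$ by Corollary 2. \quad $\Box$
\medskip

{\sc Corollary 4} (approximate Sato--Tate law). {\it There is an absolute
constant $C$ such that for any odd $q$, any $a\ne0$, any $n\ge10$ greater than
$\deg a$, and any interval $I\subset[0,\pi]$,
$$\Big|\frac{\#\{P:\deg P=n,\ \theta_P\in I\}}{\#\{P:\deg P=n\}}
-\frac2\pi\int_I\sin^2\theta\,d\theta\Big|\le Cq^{-1/2500}.$$
In particular, the proportion of each sign is $\frac12+O(q^{-1/2500})$.}
\medskip

{\it Proof.} We may assume that $L=[q^{1/2500}/2]$ is at least $1$.
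Symmetrizing Selberg's polynomials (\cite{M}, Chapter 1), we enclose the
indicator function of $I$ between two even trigonometric polynomials of degree
$\le L$. They are bounded by an absolute constant, and the integral of their
difference is $O(1/L)$. Their coefficients in the orthonormal system
$X_0,\dots,X_L$ are $O(1)$. Hence the left-hand side is
$$O\Big(\frac1L+\sum_{k=1}^L|\langle X_k(\theta_P)\rangle_n|\Big).$$
We have $[n/10]\ge n/20$ and $\frac1{40}-\frac{53}{2500}>\frac1{300}$. So by
(\ref{mean}) each term of the sum is at most $2nq^{-n/300}$, which is
$O(q^{-1/60})$ uniformly in $n\ge10$. \quad $\Box$

\section{Three problems}

{\sc Problem 1.} To prove the exact Sato--Tate law for one fixed $q$. Theorem 2
holds for all $k$, but the sheaf $\cL$ has rank $(k+1)^n$. For large $k$ one
should therefore expect to need cancellation between the Frobenius eigenvalues,
and not only a bound on their number.
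\medskip

{\sc Problem 2.} To calculate the complexes $\Psi_l$ for groups of any size,
and to find the true range of vanishing in Theorem 2. We have used only their
cohomology in dimension zero.
\medskip

{\sc Problem 3.} To prove Corollary 3 for small fields, such as $\F_3$.

\end{document}
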